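\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\maxex}{maxexcess}
\newcommand{\eps}{\varepsilon}

\title{Short routes in low-cost networks on arbitrary terrain
  \emph{via} Poisson chords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aldous and Kendall linked $n$ cities in a flat square by a network
barely longer than their Steiner tree, with routes only $O(\log n)$
longer on average than straight lines. We show that a polylogarithmic
excess needs neither flatness nor averaging. Let a Riemannian sphere or
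disc of area $A$, with no restriction on curvature, be covered by $N$
balls of radius $r$. Then some network of length $O(Nr+(A/r)\log^2N)$
joins every pair of centres by a route within $O(r\log^2N)$ of their
geodesic distance. In particular, on any landscape of bounded slope,
adding length $\eps n$ to the Steiner tree brings the excess of every
route down to $O(\eps^{-1}\log^4n)$. Likewise every planar
triangulation on $n$ vertices has a spanning subgraph with $(1+\eps)n$
edges and additive error $O(\eps^{-1}\log^4n)$. The Poisson line
process is replaced by a Poisson sample from a Crofton measure that
exists for every planar metric. The same measure determines, up to
logarithms, the worst-case cost of small stretch: any set of vertices
in a weighted planar graph can be linked with stretch $1+\eps$ using
$O(\eps^{-1}\log^3(1/\eps))$ times the length of its Steiner tree.
This improves Klein's $O(\eps^{-4})$, and order $\eps^{-1}$ is
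necessary.
\end{abstract}

\section{Introduction}\label{sec:intro}

Cheap networks can have surprisingly direct routes. Aldous and Kendall
\cite{AK} showed that any $n$ cities in a flat square of area $n$ can
be linked by a network whose length exceeds that of the Steiner tree by
only $\eps n$, and whose routes are on average only $O(\log n)$ longer
than straight lines. They lay a sparse Poisson line process over the
tree, and compute with the invariant measure on lines.

Their motivating example, a national rail network, is shaped by
topography, and on uneven ground their argument has nothing to work
with. There is no symmetry. Geodesics bend, focus and stop being
shortest, so a randomly aimed geodesic need not help any long journey.
One might therefore take their theorem to be a special feature of the
Euclidean plane. We show that, up to powers of the logarithm, it is a
consequence of planarity, and that it holds for all pairs of cities at
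once.

\begin{definition}[Terrain]
A \emph{terrain} is a sphere or closed disc carrying a piecewise flat
or smooth Riemannian metric. The boundary may have corners.
\end{definition}

On a terrain, or in a connected graph with edge lengths, write $d$ for
the geodesic distance and $\ST(X)$ for a Steiner tree of a finite set
$X$. A \emph{network} $H$ is a connected finite union of paths. Its
total length is $\len(H)$, and $\ell_H(x,y)$ is the length of the
shortest route from $x$ to $y$ within $H$. Throughout, ``geodesic''
means shortest path, and $C$ denotes an absolute constant whose value
may change from line to line.

\begin{definition}[Maximal excess]
For a network $H$ containing $X$, put
\[
\maxex(H;X)\;=\;\max_{x,y\in X}\bigl(\ell_H(x,y)-d(x,y)\bigr).
\]
\end{definition}

\begin{theorem}[Short routes on any terrain]\label{thm:terrain}
Consider a terrain of area $A$, all of whose points lie within distance
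$r$ of a set $X$ of $N\ge2$ points. There is a network $H\supset X$
with
\begin{enumerate}
\item[(i)] $\len(H)\le C\bigl(Nr+(A/r)\log^2N\bigr)$;
\item[(ii)] $\maxex(H;X)\le Cr\log^2N$.
\end{enumerate}
\end{theorem}

The constant does not depend on the metric. The term $Nr$ is the price
of merely connecting $N$ points which are $r$ apart. In the
normalisation of \cite{AK} the theorem takes the following form. It
covers any landscape of bounded slope, and any smooth travel cost
bounded above and below.

\begin{corollary}[Cities on a landscape]\label{cor:cities}
Give $[0,\sqrt n]^2$ a terrain metric in which lengths are within a
factor $\kappa$ of Euclidean lengths. Let $X$ be any set of $n$ cities,
and let $(\log n)^{-2}\le\eps\le1$. There is a network $H\supset X$
with
\[
\len(H)-\len(\ST(X))\le\eps n,\qquad
\maxex(H;X)\le C_\kappa\,\eps^{-1}\log^4n .
\]
\end{corollary}

The lower bound of \cite[Theorem 2]{AK} shows that even on flat ground
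the excess cannot in general be $o(\sqrt{\log n})$. We do not claim
that the exponent $4$ is optimal, and for the \emph{average} excess on
\emph{flat} ground the upper bound of \cite{AK} is smaller than ours.

There is also a purely combinatorial version. Here a spanning tree
plays the part of the Steiner tree.

\begin{theorem}[Short routes in any triangulation]\label{thm:triang}
Let $0<\eps\le1$. Every planar triangulation with $n$ vertices and unit
edge lengths has a spanning subgraph $H$ with at most $(1+\eps)n$ edges
such that, for all vertices $x,y$,
\[
\ell_H(x,y)\;\le\; d(x,y)+C\eps^{-1}\log^4n .
\]
\end{theorem}

For general graphs, even $O(n)$ edges cannot avoid an additive error
which is a power of $n$ \cite{HP}.

Our last result measures routes on a multiplicative scale. It needs no
assumption on area or on the size of faces, so obstacles are allowed.

\begin{theorem}[The cost of small stretch]\label{thm:stretch}
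Let $G$ be a connected planar graph with positive edge lengths, let $X$
be a set of vertices, and let $0<\eps\le\frac12$. There is a subgraph
$H\supset X$ with
\begin{enumerate}
\item[(i)] $\len(H)\le C\eps^{-1}\log^3(1/\eps)\,\len(\ST(X))$;
\item[(ii)] $\ell_H(x,y)\le(1+\eps)\,d(x,y)$ for all $x,y\in X$.
\end{enumerate}
For some $G$ and $X$, property (ii) forces
$\len(H)\ge\len(\ST(X))/(3\eps)$.
\end{theorem}

Such subgraphs are called subset spanners. They were introduced by
Klein \cite{Kl}, whose factor $O(\eps^{-4})$ is the best published
bound we know of. A factor $O(\eps^{-1})$ was known for Steiner
networks in the Euclidean plane \cite{BT}.

Here is the idea of the proofs. The distances between boundary points
of \emph{any} planar region can be written as the measure of a set of
separating ``walls'', just as Euclidean distance is the measure of a
set of separating lines. Once some geodesic chords have been built, the
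excess of a route is at most twice the measure of the walls which those
chords leave exposed. A plain Poisson sample of chords can leave too
much exposed, because the measure may be very singular. We repair this
by building, for each sampled wall, a fan of chords with one end
rounded at every dyadic scale. The cost is controlled by area. This is
the content of Section \ref{sec:chords}. Section \ref{sec:network} cuts
the terrain into a hierarchy of regions so that a geodesic makes only
$O(\log N)$ crossings, and proves Theorems \ref{thm:terrain} and
\ref{thm:triang} and Corollary \ref{cor:cities}. Section
\ref{sec:stretch} proves Theorem \ref{thm:stretch}. Earlier work and
the sources of our tools are discussed in Section \ref{sec:closing}.

\section{The Poisson chord network}\label{sec:chords}

A \emph{cell} is a finite connected plane graph with positive edge
lengths, each edge being regarded as an interval. Its \emph{boundary}
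is the closed walk round the outer face, parametrised by length over
$[0,P]$. We identify boundary points with parameter values, so that a
point passed twice is counted twice. Write $D(a,b)$ for distance within
the cell, and put $D(J)=D(a,b)$ for an interval $J=[a,b]$. The
\emph{area} of a cell is the sum of the squared perimeters of its
bounded faces.

If $a\le a'\le b'\le b$, then every path from $a$ to $b'$ meets every
path from $a'$ to $b$. Reconnecting two geodesics at a common point
gives
\begin{equation}\label{eq:cross}
D(a,b')+D(a',b)\;\ge\;
\max\bigl\{D(a,b)+D(a',b'),\;D(a,a')+D(b',b)\bigr\}.
\end{equation}

\subsection{A substitute for the measure on lines}

We call an interval $w=[u,v]\subset[0,P]$ a \emph{wall}, and put
$s(J)=\frac12(|J|-D(J))$, with $s(\emptyset)=0$.

\begin{lem}[Crofton formula]\label{lem:crofton}
There is a measure $\mu$ on walls, of total mass $P/2$, such that
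$\mu\{w\subset J\}=s(J)$ for every interval $J$. The walls with exactly
one end in $J$ have mass $D(J)$. Those with at least one end in $J$
have mass at most $|J|$.
\end{lem}

\begin{proof}
Put $F(a,b)=s([a,b])$ for $a\le b$ and $F(a,b)=0$ otherwise. This
function is continuous. Its increment
$F(a,b)-F(a',b)-F(a,b')+F(a',b')$ is non-negative for rectangles above
the diagonal by \eqref{eq:cross}. It vanishes below the diagonal, and
equals $s([c,c'])\ge0$ on a square $[c,c']^2$. Every rectangle splits
into rectangles of these three kinds. So $F$ is the distribution
function $\mu\{u\ge a,\,v\le b\}$ of a measure with atomless marginals.

The walls with $u<a<v\le b$ have mass
\[
s([0,b])-s([0,a])-s([a,b])=\tfrac12\bigl(D(0,a)+D(a,b)-D(0,b)\bigr).
\]
Similarly those with $a\le u<b<v$ have mass
$\frac12(D(a,b)+D(b,P)-D(a,P))$. Since $0$ and $P$ are the same point,
the sum is $D(a,b)$. Finally $D(J)+s(J)\le|J|$.
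\end{proof}

The same formula applied to a convex Euclidean region gives the
intensity measure of the unit-rate Poisson line process used in
\cite{AK}.

To \emph{build the chord} $Q=[a',b']$ is to add a geodesic from $a'$ to
$b'$, at cost $D(Q)$. Given a finite family of built chords, a wall
$w\subset J$ is \emph{screened in $J$} if $w\subset Q\subset J$ for
some built chord $Q$. Otherwise it is \emph{exposed in $J$}.

\begin{lem}[Exposed mass bounds excess]\label{lem:exposed}
Let $H$ consist of the boundary and the built chords. For $J=[a,b]$,
\[
\ell_H(a,b)-D(a,b)\;\le\;2\mu\{w\text{ exposed in }J\}.
\]
\end{lem}

\begin{proof}
The network $H$ is itself a cell with the same boundary, so it has its
own $s_H$ and $\mu_H$. We have $s_H\le s$, with equality on built
chords. List the maximal built chords contained in $J$ from left to
right as $Q_1,\dots,Q_k$. The indices $i$ for which a given wall lies
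in $Q_i$ are consecutive. Hence the set $U$ of screened walls satisfies
\[
\mu(U)=\sum_i s(Q_i)-\sum_i s(Q_i\cap Q_{i+1}),
\]
and the same identity holds for $\mu_H$ and $s_H$. Therefore
$s_H(J)\ge\mu_H(U)\ge\mu(U)$. The excess equals $2(s(J)-s_H(J))$, which
is at most $2(s(J)-\mu(U))$.
\end{proof}

The next lemma bounds the cost of sampling chords from $\mu$. It is a
discrete form of an argument of Ivanov \cite{Iv}.

\begin{lem}[Area bounds cost]\label{lem:area}
In any cell, $\int D(w)\,\mu(dw)\le\frac12\area$.
\end{lem}

\begin{proof}
Divide the boundary into arcs $I_i=[a_i,a_{i+1}]$ of equal length $t$,
indexed cyclically. On the whole cell put $f_i=D(a_i,\cdot)$ and
$g_i=f_{i+1}-f_i$. Consider the form $\omega=\sum_if_i\,dg_i$ along the
edges.

Let $z$ be an interior point of an edge at which all the $f_i$ are
differentiable. Each $f_i'(z)=\pm1$ records the side from which
geodesics from $a_i$ arrive at $z$. We claim that this sign changes at
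most twice as $i$ goes round. Otherwise four sources in cyclic order
arrive from alternate sides. The two geodesics arriving from one side
contain a path joining their sources and avoiding $z$, and so do the
other two. These paths must meet. Switching at the meeting point gives
one source geodesics arriving from both sides, contrary to
differentiability. Thus $\sum_i|g_i'(z)|\le4$.

Take a bounded face of perimeter $p$ and a point $z_0$ on it. Round
this face,
\[
\Bigl|\oint\omega\Bigr|
=\Bigl|\sum_i\oint\bigl(f_i-f_i(z_0)\bigr)\,dg_i\Bigr|
\le\frac p2\cdot4p .
\]
Summing over faces shows that the integral of $\omega$ round the
boundary is at most $2\area$ in absolute value.

Now let $b$ run round the boundary from $a_{i+1}$ to $a_i$. By Lemma
\ref{lem:crofton}, $dg_i(b)$ is twice the mass of walls with one end in
$I_i$ and the other in $db$. For such a wall, $|f_i(b)-D(w)|\le t$. The
arc $I_i$ itself contributes at most $2t^2$ to $\oint f_i\,dg_i$. Each
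wall has two ends, so the boundary integral of $\omega$ tends to
$4\int D\,d\mu$ as $t\to0$.
\end{proof}

\subsection{Fans of random chords}

Call a path \emph{$\delta$-straight} if each of its subpaths is at most
$\delta$ longer than the distance between the ends of that subpath.

\begin{theorem}[Poisson chords]\label{thm:chords}
Let $0<r\le\delta$ and $M\ge2$. Consider a cell of perimeter $P\le Mr$
whose boundary consists of at most $14$ $\delta$-straight arcs, called
sides. One can build chords of total length at most $C(\area/r)\log M$
so that, for all boundary points $a,b$,
\[
\ell_H(a,b)-D(a,b)\;\le\;C(\delta+r\log M).
\]
\end{theorem}

\begin{proof}
Put the origin at the end of a side. Let $\Pi_1,\Pi_2$ be independent
Poisson processes of walls, each of intensity $\mu/r$. Write
$\lfloor u\rfloor_j$ for $u$ rounded down to a multiple of $2^jr$.
Build
\begin{enumerate}
\item[(a)] the chord $w$, for each $w\in\Pi_1$;
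\item[(b)] the chords $[\lfloor u\rfloor_j,v]$, for each
  $w=[u,v]\in\Pi_2$ and each integer $j\ge0$ with $2^jr\le6D(w)$.
\end{enumerate}
In (b) there are at most $C\log M$ chords for each wall, each of length
at most $7D(w)$. By Lemma \ref{lem:area} the mean total length is at
most $C(\area/r)\log M$.

Fix $J=[a,b]$. We bound the mass exposed in $J$. The walls lying within
a single side have mass at most $14\cdot\delta/2$. The other walls in
$J$ fall into at most $91$ classes, according to the sides $\sigma$ and
$\tau$ containing their left and right ends. Fix one class $W$.

\emph{Step 1: locating the exposed walls.} Give $w=[u,v]$ the score
\[
\phi(w)=u-v+3D(w).
\]
Let $\rho=[u_0,v_0]$ be a wall of $\Pi_1\cap W$ of least score, and let
$Y$ be the mass of the walls in $W$ of smaller score. If
$\Pi_1\cap W$ is empty, put $Y=\mu(W)$; there is then nothing more to
bound. By the Poisson void probabilities, $Y/r$ is stochastically
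dominated by a unit exponential variable.

Suppose that $w\in W$ is exposed and $\phi(w)\ge\phi(\rho)$. We claim
that
\begin{equation}\label{eq:anchor}
|u-u_0|\le3D(w)+3\delta .
\end{equation}
Put $t=|u-u_0|+|v-v_0|$. Since $\rho$ is built, $w\not\subset\rho$. If
$w\supset\rho$, the inequality of scores reads
$t\le3D(w)-3D(\rho)$, and \eqref{eq:anchor} follows. Otherwise the ends
of $w$ and $\rho$ interlace. The inequality of scores gives
$D(\rho)\le D(w)+t/3$. Straightness of the sides and \eqref{eq:cross}
then give
\[
t-2\delta\le D(u,u_0)+D(v,v_0)\le D(w)+D(\rho)\le2D(w)+t/3 ,
\]
which again yields \eqref{eq:anchor}.

The walls in $J$ with $|u-u_0|<6\delta$ or $u<a+r$ have mass at most
$13\delta$. All the remaining exposed walls satisfy
$D(w)\ge|u-u_0|/6$.

\emph{Step 2: screening them.} Condition on $\Pi_1$. Call an interval
$I=[i2^jr,(i+1)2^jr)$, with $j\ge0$, \emph{admissible} if
$a\le\inf I<P$ and $|I|\le\dist(I,u_0)$. The maximal admissible
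intervals are disjoint, and they cover the left ends of all the
remaining walls. The dyadic parent of such an interval either contains
$a$ or lies within its own length of $u_0$. Hence there are boundedly
many of each length, and $m\le C\log M$ in all.

For each such $I$ let $W_I$ be the set of walls in $J$ with $u\in I$
and $D(w)\ge|I|/6$. Every remaining exposed wall lies in some $W_I$.
Let $v^*$ be the largest right end of a wall of $\Pi_2\cap W_I$. The
chord $[\inf I,v^*]$ was built in (b), lies in $J$, and screens every
wall of $W_I$ with $v\le v^*$. Let $Y_I$ be the mass of the walls of
$W_I$ with $v>v^*$, or of all of $W_I$ if $\Pi_2\cap W_I$ is empty. The
sets $W_I$ are disjoint. So the variables $Y_I/r$ are conditionally
independent, and each is dominated by a unit exponential.

\emph{Step 3: all pairs at once.} The exposed mass in the class $W$ is
at most $13\delta+Z$, where $Z=Y+\sum_IY_I$. We have
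$\mathbb E\,e^{Z/(2r)}\le2^{C\log M+1}$. Thus, for a large enough $C$,
with probability at least $2/3$ we have $Z\le Cr\log M$ simultaneously
for all classes and all of the at most $(M+1)^2$ intervals $J$ whose
ends are multiples of $r$. With probability at least $2/3$ the total
length is at most three times its mean. Choose an outcome with both
properties and apply Lemma \ref{lem:exposed}. Rounding general $a,b$ to
multiples of $r$ adds at most $4r$ to the excess.
\end{proof}

\section{A low-cost network on any terrain}\label{sec:network}

The additive results all follow from one statement about weighted
triangulations.

\begin{prop}\label{prop:main}
Let $G$ be a triangulation of the sphere with edge lengths in $(0,r]$,
and let $A$ be the sum of the squared perimeters of its triangles.
Suppose that every vertex is within distance $r$ of a set $X$ of
$N\ge2$ vertices. Then there are a spanning tree $T$, a subtree
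$T'\supset X$, and sets of edges $B$ and $R$, with
\[
\len(T')\le CNr,\qquad \#B\le CN,\qquad \len(R)\le C(A/r)\log^2N,
\]
such that
\begin{enumerate}
\item[(a)] $T'\cup B\cup R$ is a network with maximal excess at most
  $Cr\log^2N$ on $X$;
\item[(b)] $T\cup B\cup R$ has maximal excess at most $Cr\log^2N$ on
  the set of all vertices.
\end{enumerate}
\end{prop}

The tree supplies nearly straight paths, the edges of $B$ close them up
into a hierarchy of cells, and $R$ consists of Poisson chords in these
cells.

\subsection{A light tree of nearly straight paths}

Fix a root $o\in X$ and put $\delta=4r\log_2N+2r$. A \emph{root path}
is the path in $T$ from a vertex to $o$.

\begin{lem}\label{lem:tree}
There are a spanning tree $T$ and a subtree $T_0\supset X$ such that
$\len(T_0)\le14Nr$, every vertex is within $r$ of $T_0$ along $T$, and
every root path is $\delta$-straight.
\end{lem}

\begin{proof}
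Call $d(o,\cdot)$ the height. Start a traveller at each point of $X$,
and let it follow a geodesic towards $o$ until its height is a multiple
of $5r$. Now treat the levels $5rk$ from the top down. While two
parties of travellers on the current level are within distance $4r$,
the smaller walks along a geodesic to the larger and joins it, ties
being broken arbitrarily. Then each remaining party departs along a
geodesic towards $o$ and stops at the next level.

The points of departure, over all levels, are pairwise more than $4r$
apart. Every point of every edge is within $3r/2$ of $X$, so there are
at most $N$ departures. There are fewer than $N$ mergers. The union of
all the walks therefore has length at most $5rN+5rN+4rN$. A traveller
makes at most $\log_2N$ merging walks, since its party at least doubles
each time. So the union contains a route from each $x\in X$ to $o$ of
length at most $d(o,x)+4r\log_2N$.

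Let $T_0$ consist of the paths from $X$ to $o$ in a shortest-path tree
of this union. Obtain $T$ by attaching all other vertices through a
shortest-path forest grown from $T_0$. Each root path is then at most
$\delta$ longer than the distance between its ends. By the triangle
inequality the same is true of its subpaths.
\end{proof}

Walking round $T_0$, we can enlarge $X$ to a set $X'$ of at most $CN$
vertices of $T_0$ such that every vertex of $G$ is within $2r$ of $X'$
along $T$. It suffices to bound the maximal excess of $T'\cup B\cup R$
on $X'$, since this gives both (a) and (b).

\subsection{A hierarchy of cells}

The edges outside $T$ are dual to the edges of a tree $T^*$ whose nodes
are the triangles. For each point of $X'$ put a token on an incident
triangle. A \emph{piece} is a subtree of $T^*$, and its \emph{exits}
are the edges of $T^*$ that leave it. Recall that a tree with weighted
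nodes has a \emph{centroid}, a node whose removal leaves components of
at most half the total weight.

Begin with the single piece $T^*$. At each step, split every piece
which holds a token by removing two triangles, possibly equal. One is a
centroid for the tokens. The other is a centroid for the weight which
counts the exits at each triangle. The components left over are new
pieces. Pieces without tokens are never split.

A new piece holds at most half the tokens of its parent. By induction
it has at most $4/2+2=4$ exits. So the process ends after
$h\le C\log N$ steps, when all triangles with tokens have been removed.
Another induction shows that a piece with $m\ge1$ tokens gives rise to
at most $2m-1$ splits. Hence at most $CN$ triangles are removed.

Let $\Gamma_j$ consist of $o$, the edges of the triangles removed in
the first $j$ steps, and the root paths of their vertices. Then
$X'\subset\Gamma_h$. Let $B$ be the set of edges of all removed
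triangles, and let $T'$ be the union of $T_0$ with the root paths of
their vertices. Each of these paths adds length at most $r$ to $T_0$.
So $B$ and $T'$ obey the stated bounds, and
$\Gamma_h\subset T'\cup B$.

The faces of $\Gamma_j$ correspond to the triangles removed so far and
the current pieces. Indeed this is true of the union of $T$ with the
edges of those triangles, and $\Gamma_j$ is obtained from that union by
pruning leaves. For $j\ge1$, cutting along $\Gamma_j$ turns each piece
into a cell.

The boundary of this cell contains at most four edges outside $T$,
namely those dual to the exits. Between them it walks in $T$. It can
reverse direction only at a vertex of degree one in $\Gamma_j$, and
only $o$ can be such a vertex. So the boundary consists of at most four
edges and five simple paths of $T$. Each simple path is made of at most
two subpaths of root paths. Distances in the cell are at least
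distances in $G$. The cell therefore has at most $14$ $\delta$-straight
sides, and perimeter at most $CNr$.

Apply Theorem \ref{thm:chords}, with $M=CN$, once to each piece created
in steps $1,\dots,h$. Let $R$ be the set of edges of $G$ traversed in
full by the resulting chords; any partly traversed edge is already in
$\Gamma_h$. A triangle belongs to at most $h$ of these pieces, so
\[
\len(R)\le Ch\,(A/r)\log N\le C(A/r)\log^2N .
\]
Put $H=T'\cup B\cup R$. Choose $\Delta=Cr\log N$ to exceed both
$\delta$ and the excess bound of Theorem \ref{thm:chords}.

\subsection{Navigating the hierarchy}

Call a path in $G$ a \emph{crossing} if, for some $j\ge1$, its ends lie
on $\Gamma_j$ and the rest of it avoids $\Gamma_j$. A crossing lifts to
a path between two boundary points of a cell. Thus it can be replaced
by a route in $H$ which is at most $\Delta$ longer.

\begin{lem}\label{lem:onestep}
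Suppose that a path $\gamma$ has its ends on $\Gamma_{j+1}$ and, apart
from its ends, avoids $\Gamma_j$. Then $H$ joins these ends by a route
of length at most $\len(\gamma)+25\Delta$.
\end{lem}

\begin{proof}
The interior of $\gamma$ lies in one face $F$ of $\Gamma_j$. A root
path which meets $\Gamma_j$ stays in $\Gamma_j$ from then on. Hence the
only parts of $\Gamma_{j+1}$ inside $F$ come from the two triangles, if
any, removed from $F$. They are covered by six edges and six root
paths, all $\delta$-straight.

Follow $\gamma$. On meeting one of these twelve paths for the first
time, travel along it to the last point at which $\gamma$ meets it, and
continue from there. Each such replacement costs at most $\delta$. The
parts of $\gamma$ which are not replaced form at most $13$ crossings.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $\gamma$ be a geodesic between two points of $X'$. Let $\gamma_j$
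be the part of $\gamma$ between its first and last points on
$\Gamma_j$, so that
$\gamma_0\subset\gamma_1\subset\dots\subset\gamma_h=\gamma$. The first
non-empty $\gamma_j$ is either the single point $o$ or a path to which
Lemma \ref{lem:onestep} applies. After that, $\gamma_{j+1}$ is obtained
from $\gamma_j$ by adding at most two such paths. The total excess is
at most $(2h+1)\cdot25\Delta\le Cr\log^2N$.
\end{proof}

\subsection{Triangulations, surfaces and cities}

\begin{proof}[Proof of Theorem \ref{thm:triang}]
Here $A\le18n$. Put $r=C_1\eps^{-1}\log^2n$, and let $X$ be a maximal
set of vertices at pairwise distances greater than $r$. If $X$ is a
single vertex, a shortest-path tree rooted there has excess at most
$2r$. Otherwise the balls of radius $r/2$ about $X$ are disjoint and
each contains at least $r/2$ vertices, so $N\le2n/r$. The graph in
Proposition \ref{prop:main}(b) has at most $n+C(n/r)\log^2n$ edges.
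This is at most $(1+\eps)n$ when $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:terrain}]
A smooth terrain is $(1+\theta)$-bi-Lipschitz to a piecewise flat one,
for any $\theta>0$. The diameter is at most $2Nr$, so taking
$\theta=1/N$ changes excesses by at most $Cr$. If the terrain is a
disc, double it along its boundary and add the mirror image of $X$. A
network on the double can be folded back without increasing any length.
So we may assume that the terrain is a sphere made of flat triangles,
with $X$ among the vertices.

Draw a geodesic between each pair of points of $X$. Overlay each flat
triangle with a square grid of mesh $t$, and triangulate the resulting
convex polygons, using one diagonal for each intact square. As $t\to0$,
all but $O(1/t)$ of the triangles are half-squares, and the others have
perimeter $O(t)$. So for small $t$ the squared perimeters sum to at
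most $24A$, all edges are shorter than $r$, and every vertex is within
$2r$ of $X$ in the graph. Between points of $X$, graph distance equals
$d$. Apply Proposition \ref{prop:main}(a) with $2r$ in place of $r$,
noting that $\len(B)\le CNr$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cities}]
Here constants may depend on $\kappa$. We may assume that $n$ is large,
since for bounded $n$ the Steiner tree will do. Put
$r=C_1\eps^{-1}\log^2n$. A square grid provides a set $X_0$ of at most
$Cn/r^2$ points which is within $r$ of every point. Theorem
\ref{thm:terrain} gives a network on $X_0$ with maximal excess at most
$Cr\log^2n$ and length at most $C(n/r)\log^2n$. This length is at most
$\eps n/2$ when $C_1$ is large enough.

The Steiner tree of the cities has length at most $Cn$
\cite[Section 2.2]{St}. Add it to the network. Walk round it, and at
intervals of $\Lambda=C_2r\log^2n$ link the walk to $X_0$ by a path of
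length at most $r$. The links have total length at most
$r+Cnr/\Lambda$. Since $\eps\ge(\log n)^{-2}$, this is at most
$\eps n/2$ when $C_2$ is large enough. Every city is now within
$\Lambda+r$ of $X_0$ along the network. The maximal excess on the
cities is therefore at most $Cr\log^2n+4(\Lambda+r)$.
\end{proof}

\section{Networks with small stretch}\label{sec:stretch}

We now prove Theorem \ref{thm:stretch}. Errors must be controlled at
every scale, with no factor depending on the number of scales. This is
possible because the total mass of $\mu$ is only $P/2$, and each wall
will pay for only $O(\log(1/\eps))$ scales. We first obtain an excess
proportional to boundary arc length. We then cut the graph so that the
relevant arcs are comparable to distances.

\subsection{Excess proportional to arc length}

The following is a deterministic version of the fans in Theorem
\ref{thm:chords}.

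\begin{lem}\label{lem:cover}
Let $W$ be a set of walls of mass $m$, all lying in an interval
$\Omega$. Let $r>0$ and $\lambda\ge1$ satisfy $m\le2^{\lambda-1}r$. One
can build at most $\lambda m/r$ chords in $\Omega$ so that, in every
interval $J$, the exposed walls of $W$ have mass at most $4\lambda r$.
\end{lem}

\begin{proof}
Order $W$ by left ends and cut it into consecutive blocks of mass $r$,
with a remainder of mass less than $r$. A \emph{run} is the union of
the blocks numbered $i2^j+1,\dots,(i+1)2^j$, for some $i,j\ge0$. For
each run let $\alpha$ be the cut point at which it begins. Cut the run
by right ends into $2^j$ parts of mass $r$, ending at
$\beta_1<\dots<\beta_{2^j}$, and build the chords $[\alpha,\beta_k]$.
There are at most $\lambda$ values of $j$, and each needs at most $m/r$
chords.

Let $J=[a,b]$. Apart from mass $2r$, the walls of $W$ with $u\ge a$
form a union of at most $2\lambda$ runs with $\alpha\ge a$. In each
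run, the chord with the largest $\beta_k\le b$ screens all the walls
contained in $J$ except for mass at most $r$. If there is no such
chord, those walls have mass at most $r$ already.
\end{proof}

\begin{lem}\label{lem:arc}
In any cell one can build chords of total length at most
$CP\eps^{-1}\log^3(1/\eps)$ so that the excess between any two boundary
vertices is at most $\eps$ times the length of either boundary arc
joining them.
\end{lem}

\begin{proof}
It suffices to treat arcs $J\subset[0,P]$ and then repeat with the
origin moved half way round, since the shorter arc between two points
avoids one of the two origins in its interior. Rescale so that all
edges have length at least $1$. Let $\eta\le\frac14$ be a power of
$\frac12$, and put $\lambda=1+\log_2(1/\eta)$. We build two families of
chords.

For the first, go through the dyadic subintervals $I$ of $[0,P]$ with
$|I|\ge\eta$, in order of increasing length. Build $I$ if the mass
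currently exposed in $I$ exceeds $\eta|I|$. A wall is counted in this
way for at most one built interval, so the cost is at most $P/(2\eta)$.
Afterwards the mass exposed in each such $I$ is at most $\eta|I|$.

For the second, take each $L=1,2,4,\dots$ up to $2P$ and each window
$\Omega=[iL,(i+2)L]\cap[0,P]$, with $i\ge0$. Let $W$ consist of the
walls in $\Omega$ with $v-u\ge\eta L$. Then $\mu(W)\le L$. Apply Lemma
\ref{lem:cover} with $r=\eta L$. Each chord has length at most $2L$, so
the cost is at most $2\lambda\mu(W)/\eta$. A wall belongs to $W$ only
if $(v-u)/2\le L\le(v-u)/\eta$, and then for at most two windows. The
total cost is therefore at most $CP\lambda^2/\eta$.

Now let $J$ be an arc between vertices, with $L/2<|J|\le L$. It lies in
a window of scale $L$. So the exposed walls with $v-u\ge\eta L$ have
mass at most $4\lambda\eta L$. Split $J$ into at most $2\lambda$ dyadic
intervals of length at least $\eta L$, together with two end pieces
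shorter than $\eta L$. A wall in $J$ with $v-u<\eta L$ either lies in
one of the dyadic intervals or has an end within $\eta L$ of a point of
division. The exposed walls of the first kind have mass at most
$\eta|J|$. All walls of the second kind together have mass at most
$C\lambda\eta L$.

By Lemma \ref{lem:exposed} the excess is at most $C\lambda\eta|J|$.
Take $\eta$ to be a small multiple of $\eps/\log(1/\eps)$.
\end{proof}

\subsection{Strips and rungs}

\begin{prop}\label{prop:cell}
Every cell has a subgraph $H$, containing the boundary and of length at
most $CP\eps^{-1}\log^3(1/\eps)$, such that
$\ell_H(a,b)\le(1+28\eps)D(a,b)$ for all boundary vertices $a,b$.
\end{prop}

\begin{proof}
\emph{Step 1: strips.} This step is Klein's strip decomposition
\cite{Kl}, with a fixed parameter. Call a non-trivial boundary arc
between vertices \emph{slack} if its length is at least twice the
distance between its ends. The whole boundary is slack. Take a minimal
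slack arc $\sigma$ and a geodesic $\tau$ joining its ends. Cut off the
\emph{strip} which they bound. The perimeter of the remaining cell
drops by at least $|\sigma|/2$. Repeat until only a point remains.

The strips have total perimeter at most $3P$. A path between boundary
vertices of the original cell splits into paths between boundary
vertices of strips. It therefore suffices to prove the proposition for
one strip, in which we now measure all distances.

Write $|u-u'|$ for length along $\sigma$, and $|v-v'|$ for length along
$\tau$. By minimality, $|u-u'|\le2D(u,u')$ for vertices of $\sigma$
other than the pair of its ends. Minimality also shows that no interior
vertex of $\sigma$ lies on $\tau$. Pairs on $\tau$ have no excess.
Lemma \ref{lem:arc}, applied to the strip, deals with the pairs on
$\sigma$. There remain the \emph{cross pairs}, made of an interior
vertex of $\sigma$ and a vertex of $\tau$.

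\emph{Step 2: rungs.} Go through the cross pairs $(u,v)$ in order of
increasing distance. Lay a geodesic from $u$ to $v$, called a
\emph{rung} with foot $u$, if $|u-u'|\ge8D(u,v)$ for the feet $u'$ of
all earlier rungs. Any two rungs then satisfy
\begin{equation}\label{eq:sep}
|u-u'|\ge8\max\{\len\rho,\len\rho'\}.
\end{equation}
If a rung $\rho$ from $u$ to $v$ meets a geodesic joining a cross pair
$(a,b)$, then
\begin{equation}\label{eq:meet}
|u-a|\le2\bigl(\len\rho+D(a,b)\bigr),\qquad
|v-b|\le\len\rho+D(a,b).
\end{equation}
Together these show that the rungs are disjoint. Their total length is
at most $|\sigma|$: this follows from \eqref{eq:sep} if there are
several, and a sole rung joins a closest cross pair. Cut the strip
along the rungs into cells, which we call \emph{bricks}. Their total
perimeter is at most $4|\sigma|$. Add the rungs to $H$, and apply Lemma
\ref{lem:arc} in every brick.

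\emph{Step 3: routes.} Let $\gamma$ be a geodesic joining a cross pair
$(a,b)$, and put $L=D(a,b)$. By construction there is a rung $\rho^*$
with $\len\rho^*\le L$ and with foot $u^*$ satisfying $|u^*-a|\le8L$.

Suppose first that $\gamma$ meets no rung, so that it lies in one
brick. Let $\rho$, from $u$ to $v$, be the rung bounding this brick on
the side towards $\rho^*$. Then $|u-a|\le8L$. Either $\rho=\rho^*$ or
\eqref{eq:sep} applies, and in both cases $\len\rho\le L$. As $\tau$ is
a geodesic, $|v-b|\le10L$. Thus $a$ and $b$ are joined by a boundary
arc of the brick of length at most $19L$, and their excess is at most
$19\eps L$.

Now suppose that $\gamma$ meets some rungs. If $\rho\ne\rho^*$ is one
of them, then \eqref{eq:sep} and \eqref{eq:meet} give
$8\len\rho\le2(\len\rho+L)+8L$. So every rung met has length at most
$2L$, and satisfies $|u-a|\le6L$ and $|v-b|\le3L$.

Follow $\gamma$, and on meeting a rung travel along it to the last
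point at which $\gamma$ meets it. This costs nothing, since rungs are
geodesics. Each remaining stretch of $\gamma$ crosses a single brick,
and we bound a boundary arc of that brick joining its ends. For the
stretch starting at $a$ there is an arc of length at most $8L$. For the
stretch ending at $b$ there is one of length at most $5L$. Any other
stretch joins neighbouring rungs, with feet $u,u'$, and by
\eqref{eq:sep} has an arc of length at most $\frac54|u-u'|$. No pair of
neighbours occurs twice, and all these feet are within $6L$ of $a$. So
these last arcs have total length at most $15L$. By Lemma \ref{lem:arc}
the total excess is at most $28\eps L$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:stretch}]
Embed $G$ in the sphere and cut it open along $\ST(X)$, doubling each
edge of the tree. Taking the new face as the outer face gives a cell of
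perimeter $2\len(\ST(X))$. A geodesic between points of $X$ splits into
edges of the tree and paths between boundary vertices of this cell.
Apply Proposition \ref{prop:cell} with $\eps/28$ in place of $\eps$,
and glue the tree back together.

For the lower bound take the standard example of a ladder, with
$\lceil1/\eps\rceil$ rungs of length $1$ and side edges of length
$\eps$. Let $X$ be the set of all its vertices. Omitting a rung forces
a route of length at least $1+2\eps$ between its ends, so
$\len(H)\ge1/\eps$. The two sides and one rung show that
$\len(\ST(X))\le3$.
\end{proof}

\section{Closing remarks and supplements}\label{sec:closing}

\subsection{Earlier work on short routes}

The closest precursors of Theorems \ref{thm:terrain} and
\ref{thm:triang} are \cite{AK} and Kendall's further study of Poisson
line networks \cite{Ke}. Both concern the Euclidean plane. A related
literature asks how well a discrete graph can imitate one fixed metric.
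Burago and Ivanov \cite{BI} approximate the Euclidean plane, and
Gromov hyperbolic spaces of bounded geometry, with bounded additive
error. Their approximating graphs are abstract weighted graphs, which
need not be networks in the space. For the Euclidean plane see also Cai
et al.\ \cite{Cai} and Pach and Tardos \cite{PT}. We know of no earlier
polylogarithmic bound which is uniform over all metrics on a surface,
or over all planar triangulations.

On the multiplicative side, Aldous and Lando \cite{AL} study the
trade-off between stretch and length for cities in the flat plane.
Klein's theorem \cite{Kl} has been extended to minor-free graphs
\cite{CFKL}. Chang, Krauthgamer and Tan \cite{CKT} preserve planar
distances up to a factor $1+\eps$ by graphs with few vertices, which
need not be subgraphs.

\subsection{Sources of the method}

Inequality \eqref{eq:cross} is the familiar Monge property of planar
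distances. Lemma \ref{lem:crofton} is a continuous form of the
decomposition of circular metrics into cuts \cite{CF}, and is in the
spirit of Ambartzumian's work on Hilbert's fourth problem \cite{Am}.
Lemma \ref{lem:exposed} plays the part of the Buffon computation for
the cell perimeter in \cite{AK}. The use of cyclically ordered
gradients in Lemma \ref{lem:area} is taken from Ivanov \cite{Iv}, who
traces it to work of Burago and Ivanov and of Croke and Kleiner.
Recursive separation by root paths follows Thorup \cite{Th}. Cutting
along the Steiner tree and decomposing into strips are due to Klein
\cite{Kl}. The main new step is to select geodesics according to the
Crofton measure, in dyadic fans, and to charge their cost to that
measure.

\subsection{Open questions}

What is the least possible maximal excess in Corollary \ref{cor:cities}
on the worst landscape? For fixed $\eps$ it lies between constant
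multiples of $\sqrt{\log n}$ and $\log^4n$. In our proof the hierarchy
and the fans each contribute one logarithm to the length and one to the
excess. On flat ground a single family of lines serves all scales, and
we do not know whether such sharing is always possible.

Lemma \ref{lem:area} charges a face for the square of its perimeter.
Our proof of Theorem \ref{thm:triang} therefore does not extend to
planar graphs with large faces, and we do not know whether the
statement does. Finally, can the logarithms be removed from Theorem
\ref{thm:stretch}?

\end{document}
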